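\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost isometries of noncommutative $L^p$-spaces]{Surjective almost isometries of noncommutative $L^p$-spaces are close to isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}


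\begin{abstract}
Let $M$ and $N$ be arbitrary von Neumann algebras, and let $1<p<\infty$ with $p\neq 2$.
We show that a linear bijection $T:L^p(M)\to L^p(N)$ for which $\|T\|$ and $\|T^{-1}\|$ are close to $1$ is close in norm to a surjective isometry, uniformly in $M$ and $N$.
In particular, von Neumann algebras whose $L^p$-spaces are close in the Banach--Mazur distance are Jordan $^*$-isomorphic.
For $p=2$, the same holds for maps that almost preserve the self-dual cone.

The proof rests on a distance formula. There is an absolute constant $K$ such that every bounded operator $S$ on $L^p(M)$ lies within $K\sup_{\|a\|\leq 1}\|SR_a-R_aS\|$ of a left multiplication, where $R_a$ denotes right multiplication by $a\in M$.
Hence the space of module maps on $L^p(M)$ is always hyperreflexive, which was known for injective $M$.
The recent solutions of the bicentralizer problem and of the Kadison--Kastler problem are among the ingredients.
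\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be complex Banach spaces. Call a linear bijection $T:X\to Y$ a \emph{$\delta$-isomorphism} if
$$\|T\|\leq 1+\delta \quad\text{and}\quad \|T^{-1}\|\leq 1+\delta.$$
The theorem of Amir and Cambern (\cite{Amir,Cam}) says that two compact Hausdorff spaces are homeomorphic if their spaces of continuous functions are $\delta$-isomorphic for a small $\delta$.
For classical $L^p$-spaces with $1\leq p<\infty$ and $p\neq 2$, Alspach proved that an isomorphic embedding of small distortion is close in norm to an isometry (\cite{Als}).

Let $M$ be a von Neumann algebra and $L^p(M)$ its Haagerup $L^p$-space.
Every Jordan $^*$-isomorphism $\Theta:M\to N$ induces a surjective linear isometry $\Theta_p:L^p(M)\to L^p(N)$, determined by
$$\Theta_p(\varphi^{1/p})=(\varphi\circ\Theta^{-1})^{1/p}\qquad(\varphi\in M_*^+).$$
Sherman showed that for $p\neq2$ these are, up to multiplication by a unitary, the only surjective isometries (\cite{Sher}).
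For $p=2$, they are the only unitaries carrying $L^2(M)_+$ onto $L^2(N)_+$.
This is due to Connes for $\sigma$-finite algebras (\cite{Con74}), and it is contained in general in the theorem of Leung, Ng and Wong on the Raggio transition probability (\cite{LNW}).

The stability problem asks whether these conclusions survive when isometries are replaced by $\delta$-isomorphisms.
For the algebras themselves, Ricard and Roydor proved stability for the completely bounded Banach--Mazur distance (\cite{RR}).
Roydor treated the ordinary distance under a cohomological hypothesis (\cite{Roy}), and the higher bounded Hochschild cohomology of every von Neumann algebra has since been shown to vanish (\cite{OAI-coh}).
These methods perturb a product. They are not available for $1<p<\infty$, because an operator between $L^p$-spaces does not come with any linear map between the algebras.
As far as we know, the problem has remained open in this range.

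A second problem is closely related.
Write $L_a\xi:=a\xi$ and $R_a\xi:=\xi a$, for $a\in M$ and $\xi\in L^p(M)$.
An operator commuting with every $R_a$ is a left multiplication, and one may ask whether an operator that almost commutes with them is near a left multiplication.
For $p=2$, this is a theorem of Christensen (\cite{Chr}).
Alaminos, Extremera, Godoy and Villena studied the question, in the equivalent language of hyperreflexivity, for maps from $L^p(M)$ to $L^r(M)$ (\cite{AEGV}).
They answered it when $r<p$, and for all exponents when $M$ is injective.
This leaves the case $r=p$ undecided for non-injective algebras, where one cannot average over the unitary group.

We solve both problems for all von Neumann algebras.
The distance formula holds with a constant independent of $M$ and of $p$ (see Theorem \ref{thm:dist} and Corollary \ref{cor:hyper}).
For $p\neq2$ and small $\delta$, every $\delta$-isomorphism is close to a surjective isometry (see Theorem \ref{thm:stab}).
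The theorem on self-dual cones is stable in the same sense (see Theorem \ref{thm:cone}).
No trace, separability or complete boundedness is assumed.

The idea is to move the problem from $L^p(M)$ to the standard Hilbert space $L^2(M)$, by averaging over a fine partition of unity that is free from $M$.
One then has to show that the result hardly changes when the partition is rotated.
For this we use a random unitary $u$ whose positive powers begin with one partition and whose negative powers begin with the other.
A polynomial in $u$ becomes a polynomial in $u^{-1}$ after a \emph{single} right multiplication, so the error is incurred only once (see Proposition \ref{prop:key}).
In type $\mathrm{III}_1$, the rotation can only be made to preserve the state up to some $\varepsilon$.
The argument tolerates about $\varepsilon^{-2}$ powers of $u$, and fewer are needed (see Lemma \ref{lem:clock}).

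Two recent results, at present available as preprints, are used.
The solution of the bicentralizer problem (\cite{HM26}, with another proof in \cite{Zhou}) enters only for factors of type $\mathrm{III}_1$.
The Kadison--Kastler theorem of \cite{OAI-KK} is needed for the stability results, but not for the distance formula.

\section{Notations and Preliminaries}

The letter $C$ denotes absolute constants, which may change from line to line.
Unless otherwise stated,
$$2\leq p<\infty,\qquad \frac1p+\frac1q=1,\qquad \theta:=\frac12-\frac1p=\frac1q-\frac12.$$
We refer to \cite{PX} for Haagerup $L^p$-spaces. We identify $L^1(M)$ with $M_*$, and write $\tr$ for the canonical functional on it.
If $\psi$ is a faithful normal state with density $D\in L^1(M)$, we write $\sigma_t(x)=D^{\ii t}xD^{-\ii t}$ for its modular group, $M_\psi$ for its centralizer, and $\|x\|_\psi:=\|xD^{1/2}\|_2$.
Let $x\in M$, let $g\in M$ be entire for $\sigma$, and let $2\leq r\leq\infty$.
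Kosaki's interpolation theorem (\cite{Kos}), applied to $z\mapsto x\sigma_{-\ii z}(g)$ on the strip $0\leq\operatorname{Re}z\leq1/2$, gives
\begin{equation}\label{eq:interp}
\|xD^{1/r}g\|_r\leq \sup_{t\in\mathbb R}\|xD^{1/2}\sigma_t(g)\|_2^{2/r}\ \sup_{t\in\mathbb R}\|x\sigma_t(g)\|^{1-2/r}.
\end{equation}

Fix a free ultrafilter $\CU$ on $\mathbb N$.
For von Neumann algebras $N_n$, let $\bN$ be their $C^*$-ultraproduct and let $\CN$ be the dual of the ultraproduct of their preduals.
By \cite{Ray}, $\CN$ is a von Neumann algebra in which $\bN$ is weak$^*$-dense, and $L^r(\CN)$ is the ultraproduct of the spaces $L^r(N_n)$ for $1\leq r<\infty$.
This identification respects products, the actions of $\bN$ and the positive cones.

We collect the other results from the literature that will be used repeatedly.

\begin{prop}\label{prop:known}
(a) (\cite{Chr}) If a unital $C^*$-algebra $B\subseteq\mathcal L(H)$ has a cyclic vector, then
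$\dist(X,B')\leq C\sup\{\|Xb-bX\|: b\in B,\ \|b\|\leq1\}$ for all $X\in\mathcal L(H)$.

\noindent
(b) (\cite{LPP,HMu}) Let $B$ be a $C^*$-algebra, and let $a_i\in B$ and $g_i\in B^*$ be finite families with $\sum a_ia_i^*\leq\alpha$ and $\sum a_i^*a_i\leq\alpha$.
If $r_i$ are independent random signs, then $|\sum g_i(a_i)|\leq C\alpha^{1/2}\,\BE\|\sum r_ig_i\|$.

\noindent
(c) (\cite[Theorem 1.2]{Sher}) For $1<p<\infty$ with $p\neq2$, every surjective linear isometry $L^p(M)\to L^p(N)$ equals $L_w\Theta_p$, for a unitary $w\in N$ and a Jordan $^*$-isomorphism $\Theta:M\to N$.

\noindent
(d) (\cite[Theorem 3.8]{LNW}) A bijection between the normal state spaces of two von Neumann algebras that preserves $\la\varphi^{1/2},\psi^{1/2}\ra$ is induced by a Jordan $^*$-isomorphism.

\noindent
(e) (\cite{OAI-KK}) For every $\gamma>0$ there is $\gamma'>0$ with the following property. Two unital von Neumann algebras on the same Hilbert space, whose unit balls are at Hausdorff distance less than $\gamma'$, are conjugate by a unitary within $\gamma$ of $1$.
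\end{prop}

A bounded bilinear form $c$ on $L^p(M)\times L^q(M)$ will be called \emph{$\delta$-balanced} if
$$|c(\xi a,\eta)-c(\xi,a\eta)|\leq\delta\|\xi\|_p\|a\|\|\eta\|_q\qquad(\xi\in L^p(M),\ a\in M,\ \eta\in L^q(M)).$$
The forms $(\xi,\eta)\mapsto\tr(a\xi\eta)$ with $a\in M$ will be called \emph{exact}.
We associate with $c$ the continuous, positively homogeneous function
$$F(\varphi):=c(\varphi^{1/p},\varphi^{1/q})\qquad(\varphi\in L^1(M)_+).$$

\begin{lem}\label{lem:basic}
Let $c$ be $\delta$-balanced. All sums below are finite.

\noindent
(a) If $\sum_{i=1}^n\xi_i\eta_i=0$, then $|\sum c(\xi_i,\eta_i)|\leq\sqrt n\,\delta\sum\|\xi_i\|_p\|\eta_i\|_q$.

\noindent
(b) If the inequality in (a) holds for all $n$ with a constant $K$ in place of $\sqrt n$, then $c$ is within $K\delta$ of an exact form.

\noindent
(c) If $\varphi_i\geq0$ have orthogonal supports, then $|F(\sum\varphi_i)-\sum F(\varphi_i)|\leq\delta\|\sum\varphi_i\|_1$.

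\noindent
(d) Suppose that, for all positive $\varphi_i$ and $\varphi_j'$ with $\sum\varphi_i=\sum\varphi'_j$,
\begin{equation}\label{eq:additive}
\Big|\sum F(\varphi_i)-\sum F(\varphi_j')\Big|\leq K\delta\Big\|\sum\varphi_i\Big\|_1.
\end{equation}
Then $c$ is within $(K+7)\delta$ of an exact form.
\end{lem}
\begin{proof}
(a) We may assume that $\|\xi_i\|_p=1$. Then $h:=(\sum\xi_i\xi_i^*)^{1/2}$ has norm at most $\sqrt n$.
Write $\xi_i=ha_i$, where the $a_i$ are contractions whose left supports lie under the support of $h$.
Then $\sum a_i\eta_i=0$, and we compare $c(ha_i,\eta_i)$ with $c(h,a_i\eta_i)$.

\noindent
(b) Give $L^p(M)\otimes L^q(M)$ the projective norm. The restriction of $c$ to the kernel of the product map has norm at most $K\delta$. Let $c'$ be a Hahn--Banach extension of it.
Then $c-c'$ factors through a linear functional on $L^1(M)$. This functional is bounded, since each element of $L^1(M)$ is a product $\xi\eta$ with $\|\xi\|_p\|\eta\|_q=\|\xi\eta\|_1$.

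\noindent
(c) Put $\varphi:=\sum\varphi_i$, and average $c(\varphi^{1/p}v,v\varphi^{1/q})$ over symmetries $v$ that take independent signs on the supports of the $\varphi_i$.

\noindent
(d) Let $\sum\xi_j\eta_j=0$. The Jordan decompositions of the real and imaginary parts give $\xi_j\eta_j=\sum_{l=0}^3\ii^l\varphi_{jl}$.
By (a) with $n=5$, the number $c(\xi_j,\eta_j)$ is within $7\delta\|\xi_j\|_p\|\eta_j\|_q$ of $\sum_l\ii^lF(\varphi_{jl})$.
Moreover, $\sum_j\varphi_{j0}=\sum_j\varphi_{j2}$ and $\sum_j\varphi_{j1}=\sum_j\varphi_{j3}$, and each of these sums has norm at most $\frac12\sum\|\xi_j\eta_j\|_1$. Now apply \eqref{eq:additive} and (b).
\end{proof}

Let $N$ be a factor with separable predual. A faithful normal state $\psi$ on $N$ will be called \emph{admissible} in each of the following cases:
\begin{itemize}
\item $N$ is of type $\mathrm{II}_1$ and $\psi$ is the trace;
\item $N$ is of type $\mathrm{III}_\lambda$ with $0<\lambda<1$, and $\sigma_{2\pi/|\log\lambda|}=\mathrm{id}$;
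\item $N$ is of type $\mathrm{III}_1$.
\end{itemize}
In the second case such states exist, and $N_\psi$ is a $\mathrm{II}_1$ factor with $N_\psi'\cap N=\mathbb C$ (\cite[Section 4]{Con73}).
The next proposition is a form of Popa's free independence theorem (\cite{Popa}), as extended by Houdayer and Isono.

\begin{prop}\label{prop:free}
Let $\psi$ be admissible, and let $(Q,\psi)$ be the Ocneanu ultrapower of $(N,\psi)$.

\noindent
(a) $Q_\psi$ contains a diffuse abelian von Neumann algebra $\CA$ and a Haar unitary $w$ such that $N$, $\CA$ and $W^*(w)$ are free with respect to $\psi$.

\noindent
(b) Every $\delta$-balanced form over $N$ extends to a $\delta$-balanced form over $Q$ with the same norm.
\end{prop}
\begin{proof}
(a) Suppose that $N_\psi'\cap N=\mathbb C$. By \cite[Theorem A]{HI}, if $P_1,P_2\subseteq Q$ are $\sigma$-invariant and have separable preduals, then $P_1$ is free from $vP_2v^*$ for some unitary $v\in Q_\psi$.
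A factor of type $\mathrm{III}_1$ has trivial bicentralizer (\cite{HM26}), so it has a faithful normal state $\psi_0$ with $N_{\psi_0}'\cap N=\mathbb C$ (\cite[Theorem 3.1]{Haa}).
The ultrapowers of $\psi_0$ and $\psi$ are unitarily conjugate (\cite[Theorem 4.20]{AH}). The statement about $P_1$ and $P_2$ therefore holds for every admissible $\psi$.
Apply it twice, with $P_2\subseteq Q_\psi$ diffuse abelian.

\noindent
(b) Take $N_n=N$. The ultrapower of the form is $\delta$-balanced over $\CN$, by the Kaplansky density theorem. The algebra $Q$ is the corner of $\CN$ given by the support of the ultrapower state (\cite[Section 3]{AH}), and we restrict the form to this corner.
\end{proof}

Freeness will be used through the following standard fact (see \cite{VDN}).
Let $B_1$ and $B_2$ be free, and let $H$ be the GNS space of $B_1\vee B_2$. Let $H_i\subseteq H$ be the closed span of the reduced words whose first letter is in $B_i$. Then $H_1\perp H_2$, and
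\begin{equation}\label{eq:fock}
b\zeta-\psi(b)\zeta\in H_i,\qquad \|b\zeta\|=\|b\|_\psi\|\zeta\|\qquad(b\in B_i,\ \zeta\in H_i^\perp).
\end{equation}

\section{The main results}

Until the end of Lemma \ref{lem:elem}, we fix a factor $N$, an admissible state $\psi$ with density $D$, and a $\delta$-balanced form $c$ over $N$.
We take $Q$, $\CA$, $w$ and the extension of $c$ from Proposition \ref{prop:free}, and put $\CB:=N\vee W^*(w)$.

If $e\in\CA$ is a projection and $x,y\in\CB$, then
\begin{equation}\label{eq:small}
\begin{split}
\|xD^{1/p}e\|_p&\leq\psi(e)^{1/p}\big(\|x\|_\psi+\psi(e)^{1/2}\|x\|\big),\\
\|eD^{1/q}y^*\|_q&\leq\psi(e)^{1/q}\|y\|_\psi.
\end{split}
\end{equation}
Indeed, consider the free pair $(\CA,\CB)$, and let $P$ be the projection onto the span $H_\CA$ of the words that begin in $\CA$.
By \eqref{eq:fock}, $\|xP\|=\|x\|_\psi$ and $\|P^\perp e\|=\psi(e)^{1/2}$. Hence $\|xe\|\leq\|x\|_\psi+\psi(e)^{1/2}\|x\|$.
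Since $\|xD^{1/2}e\|_2=\psi(e)^{1/2}\|x\|_\psi$, the first estimate follows from \eqref{eq:interp}.
The second is H\"older's inequality for $(eD^\theta)(eD^{1/2}y^*)$.

For each $n$, choose a partition of unity $e_1,\dots,e_n$ in $\CA$ with $\psi(e_j)=1/n$.
Let $v:=\sum z_je_j$, where the $z_j$ are independent and uniformly distributed on the unit circle. Define
$$c_n(\xi,\eta):=\sum_{j=1}^nc(\xi e_j,e_j\eta)=\BE\,c(\xi v,v^*\eta)\quad\text{and}\quad\bar c(\xi,\eta):=\lim_{n\to\CU}c_n(\xi,\eta).$$
Then $\|\bar c-c\|\leq\delta$. By \eqref{eq:small}, there is an operator $\Gamma$ on $L^2(N)$ with $\|\Gamma\|\leq\|c\|$ and
$$\la\Gamma(xD^{1/2}),yD^{1/2}\ra=\bar c(xD^{1/p},D^{1/q}y^*)\qquad(x,y\in N).$$

The first lemma says that only the first letter of a random word matters, with an error that does not depend on the length of the word.
The difficulty is that the same $v$ occurs throughout the word.
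In the spirit of Lindeberg's replacement method, we pass to a sparse random word with the same covariance.

\begin{lem}\label{lem:letter}
Let $U\in\CB$ be a unitary with $\psi(U)=0$, let $m\geq1$, and put $Y:=(vU)^{m-1}v$.
If $\xi=xD^{1/p}$ and $\eta=D^{1/q}y^*$ with $x,y\in\CB$, then
$$\limsup_{n\to\infty}\big|\BE\,c(\xi Y,Y^*\eta)-c_n(\xi,\eta)\big|\leq C\delta\|x\|_\psi\|y\|_\psi.$$
\end{lem}
\begin{proof}
Expand $Y=\sum_\nu z^\nu Y_\nu$ in monomials of degree $m$. Let $s(\nu)\subseteq\{1,\dots,n\}$ be the support of the multi-index $\nu$, so that $|s(\nu)|\leq m$.
Fix $\rho\in(0,1)$. Let $I$ be a random subset of $\{1,\dots,n\}$ that contains each point independently with probability $\rho$. Put
$$f:=\sum_{j\in I}e_j,\qquad a_\nu:=\rho^{-|s(\nu)|/2}\,1_{\{s(\nu)\subseteq I\}}\,Y_\nu,\qquad X:=\sum_\nu a_\nu a_\nu^*.$$
The orthogonality of the monomials gives
\begin{equation}\label{eq:cov}
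\BE_I\sum_\nu c(\xi a_\nu,a_\nu^*\eta)=\BE\,c(\xi Y,Y^*\eta)\quad\text{and}\quad\BE_IX=1.
\end{equation}

Fix $I$ for the moment, and consider $Y^I:=(fvU)^{m-1}fv=\sum_{s(\nu)\subseteq I}z^\nu Y_\nu$.
If $\zeta\in H_\CA$, then $U\zeta\perp H_\CA$, because $\psi(U)=0$.
By \eqref{eq:fock}, $fvU\zeta=\psi(fv)U\zeta+\zeta'$, where $\zeta'\in H_\CA$ and $\|\zeta'\|\leq\psi(f)^{1/2}\|\zeta\|$.
Iterating this, we obtain for every unit vector $h$ that
$$\|Y^Ih\|\leq\psi(f)^{(m-1)/2}+\|P^\perp fvh\|+(m-1)|\psi(fv)|.$$
Here $\BE\|P^\perp fvh\|^2=\sum_{j\in I}\|P^\perp e_jh\|^2\leq1/n$ and $\BE|\psi(fv)|^2\leq1/n$.
The adjoint of $Y^I$ has the same form, with $v^*$ and $U^*$ in place of $v$ and $U$. Since $a_\nu=fa_\nu$, it follows that
$$X\leq\alpha f\quad\text{and}\quad\sum_\nu a_\nu^*a_\nu\leq\alpha,\qquad\text{where }\alpha:=\rho^{-m}\Big(\psi(f)^{(m-1)/2}+\frac m{\sqrt n}\Big)^2.$$

Define $g_\nu\in Q^*$ by $g_\nu(a):=c(\xi fa,a_\nu^*\eta)-c(\xi f,aa_\nu^*\eta)$.
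The function $t^{q/2}$ is operator concave and operator monotone. Thus, for random signs $r_\nu$,
$$\BE_r\Big\|\sum r_\nu a_\nu^*\eta\Big\|_q\leq\|(\eta^*X\eta)^{1/2}\|_q\leq\alpha^{1/2}\|f\eta\|_q,$$
and hence $\BE_r\|\sum r_\nu g_\nu\|\leq\delta\alpha^{1/2}\|\xi f\|_p\|f\eta\|_q$.
Proposition \ref{prop:known}(b) and \eqref{eq:small} now give
\begin{equation}\label{eq:row}
\Big|\sum_\nu c(\xi a_\nu,a_\nu^*\eta)-c(\xi f,X\eta)\Big|\leq C\delta\alpha\psi(f)\big(\|x\|_\psi+\psi(f)^{1/2}\|x\|\big)\|y\|_\psi.
\end{equation}

Let $n\to\infty$. Then $\psi(f)\to\rho$ and $\alpha\to1/\rho$, boundedly and in probability.
The positive operators $\alpha f-X$ are uniformly bounded, and $\BE_I\psi(\alpha f-X)\to0$ by \eqref{eq:cov}.
Therefore $\BE_I\|(\alpha f-X)\eta\|_q\leq\|y\|\,\BE_I\|\alpha f-X\|_\psi\to0$, and
$$\BE_I\,c(\xi f,X\eta)=\rho^{-1}\BE_I\,c(\xi f,f\eta)+o(1)=(1-\rho)c_n(\xi,\eta)+\rho\,c(\xi,\eta)+o(1).$$
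Take the expectation in \eqref{eq:row} and use \eqref{eq:cov}. The upper limit in the statement is then at most
$C\delta(\|x\|_\psi+\rho^{1/2}\|x\|)\|y\|_\psi+\rho\delta\|\xi\|_p\|\eta\|_q$. Finally, let $\rho\to0$.
\end{proof}

\begin{prop}\label{prop:key}
Let $0\leq\varepsilon\leq1$, and let $k\in N$ be an entire unitary with $\|\sigma_z(k)-k\|\leq\varepsilon$ for $|z|\leq1$.
Let $\xi_0=xD^{1/2}$ and $\eta_0=yD^{1/2}$, where $x,y\in N$ and $\varepsilon\|x\|\leq\|x\|_\psi$. Then
$$\big|\la\Gamma(\xi_0k),\eta_0k\ra-\la\Gamma\xi_0,\eta_0\ra\big|\leq\big(C\delta+3\varepsilon\|c\|\big)\|\xi_0\|_2\|\eta_0\|_2.$$
\end{prop}
\begin{proof}
We may assume that $x\neq0$. Let $\ell:=\lceil\|x\|^2/\|x\|_\psi^2\rceil$, so that $\ell\varepsilon^2\leq2$. Put
$$\xi:=xD^{1/p},\qquad\eta:=D^{1/q}y^*,\qquad U:=wk^*,\qquad u:=vU.$$
Let $\kappa(t):=1+t+\dots+t^{\ell-1}$ and $g(t):=\kappa(t)^2=\sum_{j=0}^{2\ell-2}g_jt^j$.
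The number $G:=\sum g_j^2=(2\ell^3+\ell)/3$ lies between $2\ell^3/3$ and $\ell^3$.
We claim that, for every value of $v$,
\begin{equation}\label{eq:flat}
\|\xi g(u)\|_p\leq4\ell^{2-1/p}\|x\|_\psi\quad\text{and}\quad\|g(u)^*\eta\|_q\leq C\ell^{1+1/p}\|y\|_\psi.
\end{equation}

Consider the free pair $\CC:=N\vee\CA$ and $W^*(w)$, with GNS space $H$.
Let $H_+$ and $H_-$ be the closed spans of the reduced words that begin with a positive and with a negative power of $w$, respectively.
Then $wH_-^\perp=H_+$ and $w^*H_+^\perp=H_-$. By \eqref{eq:fock},
\begin{equation}\label{eq:pm}
aH_\pm\perp H_\mp\quad\text{and}\quad\|a\zeta\|=\|a\|_\psi\|\zeta\|\qquad(a\in\CC,\ \zeta\in H_\pm).
\end{equation}
The circle acts by $\psi$-preserving automorphisms that fix $\CC$ and rotate $w$. Vectors of different total degree in $w$ are therefore orthogonal.

The subspace $V:=kH_-^\perp$ satisfies $uV=vH_+\subseteq V$, by \eqref{eq:pm}.
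Thus $W:=V\ominus uV$ is wandering for the unitary $u$, and the projection $P_W$ onto it satisfies $\|P_Wg(u)\|\leq G^{1/2}$.
We have $H=kH_-\oplus vH_+\oplus W$.
On the first summand, $x$ has norm $\|xk\|_\psi=\|xD^{1/2}\sigma_{\ii/2}(k)\|_2\leq2\|x\|_\psi$. On the second it has norm $\|xv\|_\psi=\|x\|_\psi$. Consequently,
$$\|xg(u)\|\leq3\ell^2\|x\|_\psi+G^{1/2}\|x\|\leq4\ell^2\|x\|_\psi.$$
By orthogonality, $\|xD^{1/2}g(u)\|_2=G^{1/2}\|x\|_\psi\leq\ell^{3/2}\|x\|_\psi$.
Both estimates remain true for $\sigma_t(u)=vw\sigma_t(k)^*$. The first half of \eqref{eq:flat} now follows from \eqref{eq:interp}.

For the second half, put $k':=\sigma_{\ii\theta}(k)$, so that $kD^\theta=D^\theta k'$. Then
$$g(u)^*\eta=\big(\kappa(u)^*D^\theta\big)\sum_{j=0}^{\ell-1}(k'w^*v^*)^jD^{1/2}y^*.$$
Since $\|\kappa(u)^*\|_\psi=\ell^{1/2}$, the first factor has norm at most $\ell^{1-\theta}$ in $L^{1/\theta}$, by \eqref{eq:interp}.
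The terms of the sum are orthogonal in $L^2$.
We have $v^*D^{1/2}y^*\perp H_+$ and $v^*k'H_-\perp H_+$, so each $k'$ in the $j$-th term acts on a vector of $H_-$.
By \eqref{eq:pm}, this term has norm $\|k'\|_\psi^j\|y\|_\psi$.

Let $\mu$ be the spectral measure of the modular operator at $kD^{1/2}$. As $k$ is unitary, $\int d\mu=\int s\,d\mu(s)=1$. Hence
$$\int s^{-1}d\mu-1=\int(s^{-1/2}-s^{1/2})^2d\mu=\|\sigma_{\ii/2}(k)-\sigma_{-\ii/2}(k)\|_\psi^2\leq4\varepsilon^2.$$
By Jensen's inequality, $\|k'\|_\psi^2=\int s^{-2\theta}d\mu\leq1+4\varepsilon^2$.
Thus $\|k'\|_\psi^j\leq\exp(2\ell\varepsilon^2)\leq\exp(4)$ for $j<\ell$. H\"older's inequality completes the proof of \eqref{eq:flat}.

The elements $g(u)v$ and $g(u)u^{1-2\ell}$ differ by a unitary on the right. Therefore \eqref{eq:flat} gives
$$\big|c\big(\xi g(u)v,\,v^*g(u)^*\eta\big)-c\big(\xi g(u)u^{1-2\ell},\,u^{2\ell-1}g(u)^*\eta\big)\big|\leq C\delta G\|x\|_\psi\|y\|_\psi.$$
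Take expectations. Terms of non-zero total degree in $z$ vanish, and we obtain
$$\Big|\sum_j\frac{g_j^2}G\Big(\BE\,c(\xi u^jv,v^*u^{-j}\eta)-\BE\,c(\xi u^{-m_j},u^{m_j}\eta)\Big)\Big|\leq C\delta\|x\|_\psi\|y\|_\psi,$$
where $m_j:=2\ell-1-j\geq1$.
Observe that $u^jv=(vU)^jv$ and $u^{-m}=U^*(v^*U^*)^{m-1}v^*$, that $\psi(U)=0$, and that $v^*$ has the same law as $v$.
Put $x':=x\sigma_{-\ii/p}(k)$ and $y':=y\sigma_{-\ii/q}(k)$. Then $\xi k=x'D^{1/p}$ and $k^*\eta=D^{1/q}y'^*$, while
$$x'D^{1/2}=\xi_0\sigma_{\ii\theta}(k)\quad\text{and}\quad y'D^{1/2}=\eta_0\sigma_{-\ii\theta}(k).$$
In particular, $\|x'w^*\|_\psi\leq2\|x\|_\psi$ and $\|y'w^*\|_\psi\leq2\|y\|_\psi$.
Lemma \ref{lem:letter} applies to the pairs $(\xi,\eta)$ and $(\xi U^*,U\eta)$. Letting $n\to\CU$, we get
$$|\bar c(\xi,\eta)-\bar c(\xi kw^*,wk^*\eta)|\leq C\delta\|x\|_\psi\|y\|_\psi.$$
The same inequality, with $(x',y',1,0)$ in place of $(x,y,k,\varepsilon)$, shows that
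$$|\bar c(\xi k,k^*\eta)-\bar c(\xi kw^*,wk^*\eta)|\leq C\delta\|x\|_\psi\|y\|_\psi.$$
Hence $\la\Gamma\xi_0,\eta_0\ra$ is within $C\delta\|\xi_0\|_2\|\eta_0\|_2$ of $\la\Gamma(\xi_0\sigma_{\ii\theta}(k)),\eta_0\sigma_{-\ii\theta}(k)\ra$.
Replacing $\sigma_{\pm\ii\theta}(k)$ by $k$ changes the latter by at most $3\varepsilon\|c\|\|\xi_0\|_2\|\eta_0\|_2$.
\end{proof}

A vector in $L^2(N)$ will be called \emph{$\psi$-elementary} if it equals $tyD^{1/2}$, where $t\geq0$ and $y$ is a partial isometry with $y^*y\in N_\psi$.

\begin{lem}\label{lem:elem}
(a) If $\xi=\sum\xi_i$ is a finite sum of $\psi$-elementary vectors with orthogonal right supports, then
$|\la\Gamma\xi,\xi\ra-\sum F(\xi_i\xi_i^*)|\leq C\delta\|\xi\|_2^2$.

\noindent
(b) The finite sums $\sum\xi_i\xi_i^*$, where the $\xi_i$ are $\psi$-elementary and have orthogonal left supports, are dense in $L^1(N)_+$.
\end{lem}
\begin{proof}
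(a) For $\xi=yD^{1/2}$ we have $F(\xi\xi^*)=c(yD^{1/p}y^*,yD^{1/q}y^*)$.
Both this number and $\la\Gamma\xi,\xi\ra$ are within $\delta\psi(y^*y)$ of $c(yD^{1/p},D^{1/q}y^*)$. This settles the case of one summand.
In general, let $k\in N_\psi$ be a symmetry that takes independent signs on the right supports. Apply Proposition \ref{prop:key} with $\varepsilon=0$, and average over the signs.

\noindent
(b) In type $\mathrm{II}_1$, this is the spectral theorem. In type $\mathrm{III}_1$, the unitary orbit of $\psi$ is dense in the normal state space (\cite{CS}).
In type $\mathrm{III}_\lambda$, put $t_0:=2\pi/|\log\lambda|$, and let $\varphi\in L^1(N)_+$ be faithful.
The unitary $[D\varphi:D\psi]_{t_0}$ implements $\sigma^\varphi_{t_0}$. It therefore equals $h^{\ii t_0}$ for a positive invertible $h$ in the centre of $N_\varphi$.
Put $\varphi_1:=h^{-1}\varphi$.
The modular group of $\varphi_1\oplus\psi$ on $M_2(N)$ has period $t_0$, so its centralizer is a $\mathrm{II}_1$ factor.
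Comparison of projections in this factor shows that $f\varphi_1=yDy^*$, with $yD^{1/2}$ elementary, whenever $f\in N_{\varphi_1}$ is a projection with $\varphi_1(f)\leq1$.
It remains to approximate $h\in N_{\varphi_1}$ by positive combinations of orthogonal projections of this kind.
\end{proof}

A unitary in a type $\mathrm{III}$ factor is in general far from being invariant under the modular group.
We correct this with a finite section of its image in Takesaki's crossed product.

\begin{lem}\label{lem:clock}
Let $N$ be of type $\mathrm{III}_\lambda$ with $0<\lambda\leq1$, and let $\omega$ be an admissible state with density $D_\omega$. Let $k\in N$ be a unitary, and let $\xi=xD_\omega^{1/2}$ with $x\in N$.
For $d\geq2$, choose isometries $s_1,\dots,s_d\in N$ with $\sum s_ns_n^*=1$, and define an isometry on $L^2(N)$ by $V_d\zeta:=d^{-1/2}\sum\zeta s_n^*$.
There are admissible states $\psi_d$ with densities $D_d=\sum h_ns_nD_\omega s_n^*$ (for scalars $h_n>0$), unitaries $k_d$ and numbers $\varepsilon_d\to0$ such that:

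\noindent
(a) $k_d$ is entire for $\sigma^{\psi_d}$, and $\|\sigma_z^{\psi_d}(k_d)-k_d\|\leq\varepsilon_d$ for $|z|\leq1$;

\noindent
(b) $V_d\xi=x_dD_d^{1/2}$, where $x_d\in N$ and $\varepsilon_d\|x_d\|\to0$;

\noindent
(c) $\|(V_d\xi)k_d-V_d(\xi k)\|_2\to0$.
\end{lem}
\begin{proof}
Put $\beta:=|\log\lambda|$ if $\lambda<1$, and $\beta:=(\log d)/(2d)$ if $\lambda=1$.
Let $h_n$ be proportional to $\exp(-\beta n)$, with $\sum h_n=1$. Then
\begin{equation}\label{eq:flow}
\sigma_t^{\psi_d}(s_mas_n^*)=e^{-\ii\beta(m-n)t}s_m\sigma^\omega_t(a)s_n^*\qquad(a\in N),
\end{equation}
so $\psi_d$ is admissible.
Write $k=\exp(\ii b)$, with $b$ self-adjoint and $\|b\|\leq\pi$.
The entire function $\chi(s):=(2\sin(s/2)/s)^2$ satisfies $\chi(0)=1$ and $\sum_{j\in\mathbb Z}\chi(s+2\pi j)=1$.
For $z\in\mathbb C$, define a $2\pi$-periodic function and the corresponding Toeplitz matrix by
$$b_z(s):=\sum_{j\in\mathbb Z}\chi(s+2\pi j-\beta z)\,\sigma^\omega_{(s+2\pi j)/\beta}(b),\qquad B_z:=\sum_{m,n=1}^ds_m\widehat{b_z}(m-n)s_n^*.$$
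The norm of a Toeplitz matrix is at most the supremum norm of its symbol. In particular, $B_0$ is self-adjoint with $\|B_0\|\leq\pi$. Put $k_d:=\exp(\ii B_0)$.

\noindent
(a) We have $\widehat{b_z}(l)=\frac1{2\pi}\int_{\mathbb R}\chi(s-\beta z)e^{-\ii ls}\sigma^\omega_{s/\beta}(b)\,ds$.
Thus $\sigma_t^\omega(\widehat{b_0}(l))=e^{\ii\beta lt}\,\widehat{b_t}(l)$ for real $t$, and \eqref{eq:flow} gives $\sigma_t^{\psi_d}(B_0)=B_t$.
It follows that $k_d$ is entire, with $\sigma_z^{\psi_d}(k_d)=\exp(\ii B_z)$.
If $\lambda<1$, then $b_z(s)=\sigma^\omega_{s/\beta}(b)$ does not depend on $z$, and we take $\varepsilon_d=0$.
If $\lambda=1$, we use the bound $|\chi'(s)|\leq C/(1+|s|^2)$ on the strip $|\operatorname{Im}s|\leq1$. It gives $\|B_z-B_0\|\leq C\beta$ for $|z|\leq1$, and we take $\varepsilon_d=C\beta$.

\noindent
(b) Take $x_d:=\sum(dh_n)^{-1/2}xs_n^*$. If $\lambda=1$, then $(dh_n)^{-1}\leq\exp(\beta d)=d^{1/2}$.
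Hence $\|x_d\|\leq d^{3/4}\|x\|$ and $\varepsilon_d\|x_d\|\leq Cd^{-1/4}(\log d)\|x\|$.

\noindent
(c) Let $K_d(s):=d^{-1}|\sum_{m=1}^de^{\ii ms}|^2$ be the Fej\'er kernel. For $\zeta\in L^2(N)$, Bessel's inequality gives
$$\|(V_d\zeta)B_0-V_d(\zeta b)\|_2^2\leq\frac1{2\pi}\int_{-\pi}^\pi K_d(s)\|\zeta(b_0(s)-b)\|_2^2\,ds.$$
Since $\beta d\to\infty$, the mass of $K_d$ outside the interval $|s|\leq(\beta/d)^{1/2}$ tends to $0$.
On this interval, both $s$ and $s/\beta$ tend to $0$ uniformly, and
$$\|\zeta(b_0(s)-b)\|_2\leq\|\zeta(\sigma^\omega_{s/\beta}(b)-b)\|_2+2\pi(1-\chi(s))\|\zeta\|_2.$$
So the integral tends to $0$.
By induction, $(V_d\xi)B_0^j-V_d(\xi b^j)\to0$ for every $j$. Summing the exponential series gives (c).
\end{proof}

\begin{thm}\label{thm:dist}
There is an absolute constant $K$ with the following property.
If $M$ is a von Neumann algebra, $1<p<\infty$, and $S$ is a bounded operator on $L^p(M)$, then there is $a\in M$ with
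$$\|S-L_a\|\leq K\sup\{\|SR_b-R_bS\|: b\in M,\ \|b\|\leq1\}.$$
The same holds with left and right multiplications interchanged.
\end{thm}
\begin{proof}
The last assertion follows by considering $\xi\mapsto S(\xi^*)^*$.
If $\delta$ denotes the supremum, then $c(\xi,\eta):=\tr(S(\xi)\eta)$ is $\delta$-balanced.
Passing to the form $(\eta,\xi)\mapsto\overline{c(\xi^*,\eta^*)}$ if necessary, we may assume that $p\geq2$.
Say that $M$ \emph{has constant $K$} if every $\delta$-balanced form over $M$ is within $K\delta$ of an exact form. We must find one constant for all $M$.

\smallskip\noindent
\emph{Step 1: finite factors.}
For a matrix algebra, the average of $c(\xi u,u^*\eta)$ over the unitary group is $0$-balanced. It is exact by Lemma \ref{lem:basic}(a) and (b), so the constant is $1$.

Let $N$ be a $\mathrm{II}_1$ factor with separable predual. Proposition \ref{prop:key} applies, with $\varepsilon=0$, to every unitary $k$, and gives $\|\Gamma R_k-R_k\Gamma\|\leq C\delta$.
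By the Russo--Dye theorem and Proposition \ref{prop:known}(a), there is $a\in N$ with $\|\Gamma-L_a\|\leq C\delta$.
Lemmas \ref{lem:elem} and \ref{lem:basic}(c) then give $|F(\varphi)-\tr(a\varphi)|\leq C\delta\|\varphi\|_1$ for all $\varphi\geq0$. Thus Lemma \ref{lem:basic}(d) applies.

\smallskip\noindent
\emph{Step 2: factors $N$ of type $\mathrm{III}_\lambda$, $0<\lambda\leq1$, with separable predual.}
Fix an admissible state $\omega_0$ with density $D_0$.
Let $\xi_i$ and $\xi_i'$ ($1\leq i<r$) be $\omega_0$-elementary vectors, some of which may be zero. Put $\varphi:=\sum\xi_i\xi_i^*$ and $\varphi':=\sum\xi_i'\xi_i'^*$.
Choose isometries $t_1,\dots,t_r\in N$ with $\sum t_it_i^*=1$, and let $\omega$ be the admissible state with density $r^{-1}\sum t_iD_0t_i^*$. Put
$$\xi:=\sum_{i<r}\xi_it_i^*\quad\text{and}\quad\xi':=\sum_{i<r}\xi'_it_i^*.$$
Then $\xi\xi^*=\varphi$ and $\xi'\xi'^*=\varphi'$, and both right supports are orthogonal to $t_rt_r^*$.
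All non-zero projections of $N$ are equivalent. We can therefore write $\xi=\varphi^{1/2}a$ and $\xi'=\varphi'^{1/2}a'$ with non-unitary co-isometries $a$ and $a'$, and find a unitary $k$ with $ak=a'$.
Thus $\|\xi k-\xi'\|_2=\|\varphi^{1/2}-\varphi'^{1/2}\|_2$.

Apply Lemma \ref{lem:clock}, and let $\Gamma_d$ be the operator associated with $c$ and $\psi_d$.
The vectors $d^{-1/2}\xi_it_i^*s_n^*$ are $\psi_d$-elementary, have orthogonal right supports, and add up to $V_d\xi$. By Lemma \ref{lem:elem}(a),
$$\Big|\la\Gamma_dV_d\xi,V_d\xi\ra-\sum F(\xi_i\xi_i^*)\Big|\leq C\delta\|\varphi\|_1,$$
and the same holds for $\xi'$.
For large $d$, Proposition \ref{prop:key} applies to $k_d$ and $\xi_0=\eta_0=V_d\xi$.
Letting $d\to\infty$, and using Lemma \ref{lem:clock}(c) and $\|\Gamma_d\|\leq\|c\|$, we obtain
\begin{multline*}
\Big|\sum F(\xi_i\xi_i^*)-\sum F(\xi'_i\xi_i'^*)\Big|\leq C\delta\big(\|\varphi\|_1+\|\varphi'\|_1\big)\\
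+\|c\|\,\|\varphi^{1/2}-\varphi'^{1/2}\|_2\big(\|\varphi\|_1^{1/2}+\|\varphi'\|_1^{1/2}\big).
\end{multline*}
Now let $\sum\varphi_i=\sum\varphi'_j$ be arbitrary finite sums of positive elements.
Approximate each term as in Lemma \ref{lem:elem}(b), and use Lemma \ref{lem:basic}(c) and the continuity of $F$.
The term containing $\|c\|$ vanishes in the limit, by the Powers--St{\o}rmer inequality.
This proves \eqref{eq:additive} with an absolute constant, and Lemma \ref{lem:basic}(d) applies.

\smallskip\noindent
\emph{Step 3: directed unions.}
Let $(M_i)$ be an increasing net with weak$^*$-dense union in $M$. Suppose that it consists either of corners, or of subalgebras invariant under the modular group of one faithful normal state.
Then the spaces $L^r(M_i)$ increase to a dense subspace of $L^r(M)$ for $r=p,q$.
If every $M_i$ has constant $K$, the restrictions of $c$ provide $a_i\in M_i$ with $\|a_i\|\leq\|c\|+K\delta$. A weak$^*$ cluster point of $(a_i)$ shows that $M$ has constant $K$.

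\smallskip\noindent
\emph{Step 4: direct integrals.}
Let $M=\int^\oplus M_t\,d\mu(t)$ be the central decomposition of an algebra with separable predual, and suppose that almost every $M_t$ has constant $K$. We show that $M$ has constant $K+1$.
Averaging over the unitary group of the centre with an invariant mean changes $c$ by at most $\delta$, and keeps it $\delta$-balanced. So assume that $c(\xi z,\eta)=c(\xi,z\eta)$ for central $z$.

Take a faithful normal state $\int\psi_t\,d\mu(t)$ with density $D$, and let $D_t$ be the density of $\psi_t$. The modular group and the core decompose accordingly, so that
$\|xD^{1/r}\|_r^r=\int\|x_tD_t^{1/r}\|_r^r\,d\mu(t)$ for $1\leq r<\infty$.
Let $M_0$ be a countable $^*$-algebra over $\mathbb Q+\ii\mathbb Q$ of entire elements, invariant under $\sigma_{\pm\ii/p}$ and $\sigma_{\pm\ii/q}$, whose unit ball is strong$^*$-dense in that of $M$.
The fibres of this ball are strong$^*$-dense in the unit ball of $M_t$ for almost every $t$.

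For $x,y\in M_0$, the set function $E\mapsto c(1_ExD^{1/p},D^{1/q}y)$ is bounded in modulus by
$$\|c\|\Big(\int_E\|x_tD_t^{1/p}\|_p^p\,d\mu\Big)^{1/p}\Big(\int_E\|D_t^{1/q}y_t\|_q^q\,d\mu\Big)^{1/q}.$$
It is therefore a measure whose density is at most $\|c\|\|x_tD_t^{1/p}\|_p\|D_t^{1/q}y_t\|_q$ in modulus.
The inequality defining $\delta$-balanced forms localizes in the same way, for each $a\in M_0$.
Outside one null set, these densities thus define $\delta$-balanced forms $c_t$ over $M_t$ with $\|c_t\|\leq\|c\|$.
Each $c_t$ is within $K\delta$ of an exact form, and hence satisfies
$$\Big|\sum c_t(\xi_i,\eta_i)\Big|\leq K\delta\sum\|\xi_i\|_p\|\eta_i\|_q+(\|c\|+K\delta)\Big\|\sum\xi_i\eta_i\Big\|_1.$$
Integration and H\"older's inequality give the same estimate for $c$ on $M_0D^{1/p}\times D^{1/q}M_0$, and then everywhere by density. Now apply Lemma \ref{lem:basic}(b).

\smallskip\noindent
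\emph{Step 5: conclusion.}
Assume first that the predual is separable.
Steps 1 and 3 cover semifinite factors, and Step 4 covers semifinite algebras.
A factor of type $\mathrm{III}_0$ is generated by an increasing sequence of semifinite subalgebras that are invariant under the modular group of a faithful normal state (\cite[Corollaire 5.3.6]{Con73}, \cite[Section 8]{HS}). Step 3 covers these factors.
Together with Step 2 this accounts for all factors, and Step 4 then covers all algebras with separable predual.

A $\sigma$-finite algebra is the directed union of its $\sigma$-invariant subalgebras with separable predual. In an arbitrary algebra, the $\sigma$-finite corners form a directed family with dense union. Two more applications of Step 3 finish the proof.
\end{proof}

The following removes the injectivity assumption from the result of \cite{AEGV} for maps on $L^p(M)$.

\begin{cor}\label{cor:hyper}
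For every von Neumann algebra $M$ and $1<p<\infty$, the space $\{L_a:a\in M\}$ of right module maps on $L^p(M)$ is hyperreflexive with constant $8K$. That is, every bounded operator $S$ satisfies
$$\inf_{a\in M}\|S-L_a\|\leq8K\sup_{\|\xi\|_p\leq1}\ \inf_{a\in M}\|S\xi-a\xi\|_p.$$
\end{cor}
\begin{proof}
Let $\gamma$ be the supremum. For every projection $e$ we have $\|R_{1-e}SR_e\|\leq\gamma$, and hence $\|[S,R_{2e-1}]\|\leq4\gamma$.
Self-adjoint contractions lie in the closed convex hull of the symmetries. Thus $\|[S,R_b]\|\leq8\gamma\|b\|$ for all $b\in M$.
\end{proof}

We turn to almost isometries. Given $T:L^p(M)\to L^p(N)$ and $\varepsilon>0$, we say that unitaries $u\in M$ and $u'\in N$ are \emph{matched} if $\|TL_u-L_{u'}T\|\leq\varepsilon$.
This relation is not linear, but it can be transferred to a Hilbert space.
The comparison of weak closures and of centres in the next proof goes back to Kadison and Kastler (\cite{KK}).

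\begin{lem}\label{lem:hilbert}
Let $2\leq p<\infty$, and let $T:L^p(M)\to L^p(N)$ be an $\varepsilon$-isomorphism. Suppose that every unitary of either algebra is matched with a unitary of the other.
If $\varepsilon$ is below an absolute threshold, then $M$ and $N$ have faithful normal unital representations $\pi$ and $\pi'$ on one Hilbert space such that
\begin{equation}\label{eq:close}
\|\pi(u)-\pi'(u')\|\leq C\varepsilon\quad\text{whenever $u$ and $u'$ are matched}.
\end{equation}
\end{lem}
\begin{proof}
Let $\rho$ be a pure state of $M$, not necessarily normal, with GNS triple $(\pi_\rho,H_\rho,\Omega)$.
By excision (\cite[Proposition 2.2]{AAP}) and the spectral theorem, there is a net of non-zero projections $f_i$ with $\|f_ixf_i-\rho(x)f_i\|\to0$ for all $x\in M$.
Choose unit vectors $\xi_i\in f_iL^p(M)$. Then $\|x\xi_i\|_p^2=\|\xi_i^*x^*x\xi_i\|_{p/2}\to\rho(x^*x)$.
Choose also unit vectors $\zeta_i\in L^{1/\theta}(N)$ with $\|T(\xi_i)\zeta_i\|_2=\|T\xi_i\|_p$. The formula
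$$V\pi_\rho(x)\Omega:=\big(T(x\xi_i)\zeta_i\big)_i$$
defines an operator from $H_\rho$ into the ultrapower of $L^2(N)$ along a cofinal ultrafilter. It satisfies
$$\|V\|\leq1+\varepsilon,\qquad\|V\Omega\|\geq1-\varepsilon,\qquad\|V\pi_\rho(u)-u'V\|\leq\varepsilon$$
for matched $u$ and $u'$.
Composing with the projection onto the cyclic subspace $H':=\overline{NV\Omega}$ preserves these properties, so we may assume that $V$ maps into $H'$.

By Kadison's transitivity theorem, every unit vector of $H_\rho$ equals $\pi_\rho(u)\Omega$ for a unitary $u$.
Hence $V$ is bounded below by $1-2\varepsilon$, and is within $C\varepsilon$ of an isometry $W$.
The projection $WW^*$ commutes with all unitaries of $N$ up to $C\varepsilon$.
By Proposition \ref{prop:known}(a), it is within $C\varepsilon$ of a projection $P'$ in the commutant of $N$ on $H'$.
The polar part of $P'W$ is a unitary from $H_\rho$ onto $P'H'$ within $C\varepsilon$ of $V$.
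It provides a representation $\pi_\rho'$ of $N$ on $H_\rho$ such that the pair $(\pi_\rho,\pi'_\rho)$ satisfies \eqref{eq:close}.

Property \eqref{eq:close} passes to direct sums and ultrapowers.
By the Krein--Milman theorem, every state of $M$ is a vector state in an ultrapower of $\bigoplus_\rho\pi_\rho$.
We thus obtain a pair $(\pi,\pi')$ satisfying \eqref{eq:close} in which $\pi$ contains every cyclic representation of $M$.
By the Russo--Dye and Kaplansky theorems, the unit balls of $\pi(M)''$ and $\pi'(N)''$ are within $C\varepsilon$ of each other.

Let $z$ be the central projection of $\pi(M)''$ that carries the normal part of $\pi$.
An element of $\pi'(N)''$ within $C\varepsilon$ of $z$ commutes with the unit ball of $\pi'(N)''$ up to $C\varepsilon$.
By Dixmier's approximation theorem, $z$ is therefore within $C\varepsilon$ of a central projection $z'$ of $\pi'(N)''$.
After conjugating $\pi'$ by a unitary within $C\varepsilon$ of $1$, we may assume that $z'=z$. Restrict both representations to the range of $z$.

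Now $\pi$ is faithful and normal.
If $\pi'$ annihilated a non-zero projection $f$, a unitary $u$ matched with $u':=1-2f$ would satisfy $\|u-1\|\leq C\varepsilon$. This would force $\|u'-1\|\leq C\varepsilon$, which is false. So $\pi'$ is faithful.
Finally, the unit ball of $\pi'(N)''$ lies within $C\varepsilon$ of the weakly compact unit ball of $\pi(M)$, and hence within $C\varepsilon$ of $\pi'(N)$.
By Riesz's lemma, $\pi'(N)=\pi'(N)''$. Thus $\pi'$ is a $^*$-isomorphism onto a von Neumann algebra, and so it is normal.
\end{proof}

\begin{prop}\label{prop:lift}
Let $2\leq p<\infty$, and let $T_n:L^p(M_n)\to L^p(N_n)$ be $\delta_n$-isomorphisms with $\delta_n\to0$.
Suppose that their ultraproduct $T:L^p(\CM)\to L^p(\CN)$ equals $L_w\Theta_p$, for a unitary $w\in\CN$ and a Jordan $^*$-isomorphism $\Theta:\CM\to\CN$.
Then, for $\CU$-almost all $n$, there are unitaries $w_n\in N_n$ and Jordan $^*$-isomorphisms $\Theta_n:M_n\to N_n$ such that $\lim_\CU\|T_n-L_{w_n}(\Theta_n)_p\|=0$.
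\end{prop}
\begin{proof}
If the ultraproduct of a bounded sequence of operators $S_n$ on $L^p(N_n)$ commutes with $R_b$ for all $b\in\bN$, then $\sup_{\|b\|\leq1}\|[S_n,R_b]\|\to0$ along $\CU$. Theorem \ref{thm:dist} therefore yields the following.
\begin{itemize}
\item[($*$)] If $a\in\CN$, and $L_a$ or $R_a$ is the ultraproduct of a bounded sequence of operators, then $a\in\bN$.
\end{itemize}

Write $1=z_0+z_1+z_2$ in the centre of $\CN$, where $z_0\CN$ is the abelian summand, $z_1\Theta$ is multiplicative and $z_2\Theta$ is anti-multiplicative. For $x\in\CM$ we have
$$\Lambda_x:=TL_xT^{-1}=L_{a(x)}+R_{b(x)},$$
where $a(x):=(1-z_2)w\Theta(x)w^*$ and $b(x):=z_2\Theta(x)$. We first show that $z_2\in\bN$.

In a von Neumann algebra without abelian summand, the unit is a sum of three projections $yy^*$ with $y^2=0$, and each such $y$ is the commutator $[y,y^*y]$.
Applied to the algebras $N_n$, this shows that $z_0=(f_n)\in\bN$, where $f_nN_n$ is the abelian summand of $N_n$.
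For $x\in\bM$ and $y\in\bN$,
$$[\Lambda_x,L_y]=L_{[a(x),y]}\quad\text{and}\quad[\Lambda_x,R_y]=R_{[y,b(x)]}.$$
By ($*$), the elements $[a(x),y]$ belong to the ideal $I_1:=\bN\cap z_1\CN$, and the elements $[y,b(x)]$ belong to $I_2:=\bN\cap z_2\CN$.
The weak$^*$-closed spans of these two families contain all commutators of $z_1\CN$ and of $z_2\CN$, respectively. Hence $I_j$ is weak$^*$-dense in $z_j\CN$ for $j=1,2$.

For $\varepsilon>0$, let $E_n(\varepsilon)$ be the set of pairs $(h,h')$ of positive contractions in $N_n$ such that $h'f_n=0$ and
$$\|L_h[T_nL_xT_n^{-1},R_y]\|\leq\varepsilon,\qquad\|L_{h'}[T_nL_xT_n^{-1},L_y]\|\leq\varepsilon$$
for all contractions $x\in M_n$ and $y\in N_n$. This set is convex and weak$^*$-compact.
Let $\varphi_n$ be any normal states of $N_n$, with ultraproduct $\varphi$.
There are positive contractions $h_j\in I_j$ with $\varphi(z_0+h_1+h_2)>1-\varepsilon$. Suitable representing sequences of $(z_0+h_1,h_2)$ lie in $E_n(\varepsilon)$ for almost all $n$.
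As the states were arbitrary, the following holds for almost all $n$: each normal state of $N_n$ exceeds $1-\varepsilon$ at $h+h'$ for some $(h,h')\in E_n(\varepsilon)$.
By the Hahn--Banach separation theorem, $E_n(\varepsilon)$ then contains a pair with $h+h'\geq1-\varepsilon$.

Letting $\varepsilon$ tend to $0$ slowly along $\CU$, we obtain positive contractions $h,h'\in\bN$ with
$$h+h'\geq1,\qquad h'z_0=0,\qquad L_hR_{[y,b(x)]}=0,\qquad h'[a(x),y]=0$$
for all $x\in\bM$ and $y\in\bN$.
The last two relations give $hz_2=0$ and $h'z_1=0$. Therefore $z_2=h'\in\bN$.

By Dixmier's approximation theorem, $z_2$ is represented by central projections $z^{(n)}\in N_n$.
Replace the summand $z^{(n)}N_n$ by its opposite algebra. This leaves the Banach space $L^p(N_n)$ unchanged, and interchanges left and right multiplications on that summand.
It also leaves unchanged the class of maps $L_{w_n}(\Theta_n)_p$, since $\xi w_n=w_n(w_n^*\xi w_n)$.
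We may thus assume that $z_2=0$.

Now $a:\CM\to\CN$ is a $^*$-isomorphism. By ($*$), applied to $TL_xT^{-1}$ and to $T^{-1}L_yT$, it maps $\bM$ onto $\bN$.
Unitaries in these $C^*$-algebras are represented by sequences of unitaries. Hence $T_n$ satisfies the hypotheses of Lemma \ref{lem:hilbert} with some $\varepsilon_n$ tending to $0$ along $\CU$.
That lemma and Proposition \ref{prop:known}(e) give $^*$-isomorphisms $\alpha_n:M_n\to N_n$ such that $\|\alpha_n(u)-u'\|\to0$, uniformly over matched pairs.

The operators $S_n:=T_n(\alpha_n)_p^{-1}$ therefore satisfy $\sup_{\|y\|\leq1}\|[S_n,L_y]\|\to0$.
By Theorem \ref{thm:dist}, $\|S_n-R_{b_n}\|\to0$ for some $b_n\in N_n$.
Then $b_n$ is invertible for almost all $n$, and $\|b_n^{\pm1}\|\to1$. So we may replace $b_n$ by the unitary $w_n$ in its polar decomposition.
It remains to put $\Theta_n:=w_n^*\alpha_n(\cdot)w_n$.
\end{proof}

\begin{thm}\label{thm:stab}
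Let $1<p<\infty$ with $p\neq2$, and let $\varepsilon>0$. There is $\delta>0$, depending only on $p$ and $\varepsilon$, with the following property.
If $M$ and $N$ are von Neumann algebras and $T:L^p(M)\to L^p(N)$ is a $\delta$-isomorphism, then
$$\|T-L_w\Theta_p\|\leq\varepsilon$$
for a unitary $w\in N$ and a Jordan $^*$-isomorphism $\Theta:M\to N$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:known}(c), the conclusion says that $T$ is within $\varepsilon$ of a surjective isometry. Passing to adjoints, we may therefore assume that $p>2$.
If the theorem fails, there are counterexamples $T_n$ with $\delta=1/n$.
Their ultraproduct is a surjective isometry, so it has the form $L_w\Theta_p$. This contradicts Proposition \ref{prop:lift}.
\end{proof}

For $p=2$, the norm carries no algebraic information, and the cone takes its place.
The algebras $\CM$ and $\CN$ are in general not $\sigma$-finite, even when all $M_n$ and $N_n$ are. For this reason we need Proposition \ref{prop:known}(d) in full generality.

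\begin{thm}\label{thm:cone}
For every $\varepsilon>0$ there is $\delta>0$ with the following property.
If $M$ and $N$ are von Neumann algebras and $T:L^2(M)\to L^2(N)$ is a $\delta$-isomorphism satisfying
$$\dist\big(T\xi,L^2(N)_+\big)\leq\delta\|\xi\|_2\qquad(\xi\in L^2(M)_+),$$
then $\|T-\Theta_2\|\leq\varepsilon$ for a Jordan $^*$-isomorphism $\Theta:M\to N$.
\end{thm}
\begin{proof}
Suppose that $T_n$ are counterexamples with $\delta=1/n$.
Their ultraproduct $T$ is a unitary that maps $L^2(\CM)_+$ into $L^2(\CN)_+$, and hence onto it, by self-duality.
It induces a bijection of normal states preserving $\la\varphi^{1/2},\psi^{1/2}\ra$. By Proposition \ref{prop:known}(d), $T$ is induced by a Jordan $^*$-isomorphism.

Let $w_n$ and $\Theta_n$ be given by Proposition \ref{prop:lift}.
Then $\dist(w_n\xi,L^2(N_n)_+)\to0$ along $\CU$, uniformly over positive unit vectors $\xi$.
If $\lambda$ is in the spectrum of $w_n$, there are such vectors with $\|w_n\xi-\lambda\xi\|_2$ arbitrarily small. On the other hand, the distance from $\lambda\xi$ to the cone is at least $|\lambda-1|/2$.
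Hence $\|w_n-1\|\to0$ and $\|T_n-(\Theta_n)_2\|\to0$, a contradiction.
\end{proof}

The proofs give no explicit value of $\delta$, and they use surjectivity. Alspach's theorem suggests the following.

\begin{question}
Is every almost isometric embedding of $L^p(M)$ into $L^p(N)$, where $p\neq2$, close to an isometric embedding, uniformly over all $M$ and $N$?
\end{question}

We close with the Amir--Cambern theorem for $L^p$-spaces. It follows from Theorem \ref{thm:stab} with $\varepsilon=1$, after rescaling the isomorphism.

\begin{cor}
For every $1<p<\infty$ with $p\neq2$, there is $\delta_p>0$ such that two von Neumann algebras $M$ and $N$ are Jordan $^*$-isomorphic if and only if the Banach--Mazur distance between $L^p(M)$ and $L^p(N)$ is less than $1+\delta_p$.
\end{cor}

\end{document}
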